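\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{informal}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\TT}{\mathbb T}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\B}{\mathsf B}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{#1}. }

\title{Simulated Annealing Reaches the Reconstruction Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Statistical physics predicts that simulated annealing on a sparse random graph stays in equilibrium for as long as the associated broadcast process on the tree is non-reconstructible. For models such as graph coloring, it has been open whether any efficient algorithm gets that far.

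We prove this prediction, in the sense of local statistics, for every non-reconstructible broadcast process on regular graphs and hypergraphs. Annealing with linearly many updates reproduces the process to any fixed accuracy. In balanced models, including the Potts antiferromagnet, its output is within relative entropy $\eps n$ of the Gibbs measure. In particular, every non-reconstructible reversible Markov chain on a regular tree is a weak limit of factors of i.i.d.

It follows that random graphs of average degree $q(\ln q+\ln\ln q+1-\ln2-o(1))$ can be $q$-colored in linear time. Combined with a recent preprint on the three-state channel, the result also $3$-colors random $5$-regular graphs. The proof adapts the doubling argument of Huang and Mossel from low-degree polynomials to Belief Propagation messages.
\end{abstract}
\maketitle

\section{Introduction}

\paragraph{\bf Broadcasting and Random Graphs.}
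Give the root of a regular tree a random color, and give each child a random color different from that of its parent. This is an example of a \emph{broadcast process}. The process is \emph{non-reconstructible} if the colors far from the root carry vanishing information about the color of the root. A random regular graph looks locally like a tree, so the broadcast process is the natural candidate for the local appearance of a random coloring of the graph. The same is true for independent sets, spin systems and other constraint satisfaction problems.

\medskip
\paragraph{\bf Non-Reconstruction vs.\ Linear-Time Algorithms.}
The cavity method identifies the reconstruction threshold with the \emph{dynamical}, or clustering, transition on the random graph \cite{MM06,KMRSZ07}. It predicts that slow Monte Carlo annealing equilibrates up to this point, and so finds solutions up to this point \cite{KMRSZ07,ZK07}. Montanari and Semerjian \cite{MS06} gave rigorous support by relating the correlation time of the dynamics to a point-to-set correlation length. Their dynamics, however, starts from an equilibrium sample, which an algorithm does not have.

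The difficulty is that non-reconstruction concerns only boundary conditions that are typical for the broadcast process. In the interesting range of parameters the tree has many other Gibbs measures. An algorithm makes small errors, and these might steer it towards one of them.

\medskip
\paragraph{\bf Our Contribution.}
We show that this does not happen.

\begin{informal}[Informal]
If a broadcast process is non-reconstructible, then simulated annealing on the random regular graph or hypergraph reproduces its local statistics, to any fixed accuracy, in linear time.
\end{informal}

For symmetric models such as colorings, the algorithm is ordinary heat-bath annealing. In general we add a uniform external field that stabilizes the proportions of the spins. For colorings, a linear-time repair then removes all remaining conflicts.

\medskip
\paragraph{\bf A Viewpoint in Terms of Factors of i.i.d.}
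Annealing for a bounded time is a local algorithm. The theorem therefore says that a non-reconstructible process is a weak limit of factors of i.i.d. So each non-reconstruction bound on a regular tree becomes a theorem about local algorithms, and about all regular graphs of large girth.

\subsection{Additional Background}
Random graphs are $q$-colorable up to average degree about $2q\ln q$, while known algorithms stop at about half of that; see \cite{ACO08}. The best proved algorithmic bound that we know for large $q$ is $q\ln q-\frac32q$, due to Achlioptas and Molloy \cite{AM97}. The reconstruction threshold exceeds this by about $q\ln\ln q$ \cite{Sly09}. Shi and Wormald \cite{SW07} $3$-colored random $4$-regular graphs. For degree five, D\'iaz et al.\ \cite{DKKKPW09} proved $3$-colorability non-constructively, under a numerically supported hypothesis on the maximum of a function of four variables.

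In $d$-regular graphs of large girth, the greedy algorithm finds independent sets of density $(\ln d+o(1))/d$ \cite{LW07}. No local algorithm improves the leading term \cite{RV17}.

Which tree-indexed Markov chains are factors of i.i.d.\ is discussed by Lyons \cite{Lyo17}. For the Ising model there are special methods, starting with \cite{NSZ22}. Our interest is in general models, where reconstruction can begin far below the Kesten--Stigum bound. Stronger forms of sampling than ours are known in smaller ranges of parameters. Efthymiou \cite{Eft22} treats sparse symmetric models in which disagreements spread subcritically. Huang, Mohanty, Rajaraman and Wu \cite{HMRW25} analyze annealing for spherical spin glasses up to a threshold set by stochastic localization.

\subsection{Definitions and Main Results}
\paragraph{\bf Graph Notation.}
Fix $d,k\ge2$ with $D:=(d-1)(k-1)\ge2$. We consider $d$-regular $k$-uniform hypergraphs; graphs are the case $k=2$. The \emph{nodes} of the incidence graph are the vertices and the hyperedges. Let $\TT$ be the infinite such hypergraph whose incidence graph is a tree. Fix a vertex $o$, and let $B_r$ be the set of vertices within distance $r$ of it. Let $G_n$ be the random hypergraph on $n$ vertices from the configuration model. As usual, high-probability statements pass to the uniform simple model.

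\begin{defi}[Broadcast process]
Let $P$ be an exchangeable law on $[q]^k$ whose one-coordinate marginal $\pi$ has full support. Draw $x_o\sim\pi$. Moving away from $o$, fill in each hyperedge according to $P$, conditioned on the spin already present.

We call $P$ \emph{non-reconstructible} if the following holds after one hyperedge at $o$ is deleted, with everything behind it. The conditional law of $x_o$ given the spins at distance $r$ tends to $\pi$ in probability as $r\to\infty$.
\end{defi}

For $k=2$ this is the usual notion for a reversible chain on the $(d-1)$-ary tree. For $s\in[0,1]$ put
\[
P_s=(1-s)\pi^{\otimes k}+sP,\qquad \psi_s=P_s/\pi^{\otimes k},
\]
and let $\mu_s$ be the law of the broadcast process of $P_s$. The Gibbs measure on a finite hypergraph $G$ is
\[
\mu_{G,s}(x)=Z_{G,s}^{-1}\prod_v\pi(x_v)\prod_a\psi_s(x_a).
\]
When $P$ is uniform on pairs of distinct colors, this is the Potts antiferromagnet, cooled from infinite to zero temperature as $s$ goes from $0$ to $1$. We call $P$ \emph{balanced} if $\E_{p^{\otimes k}}\psi_1\le1$ for every law $p$ on $[q]$. Graph and hypergraph colorings are balanced, because $\sum_cp(c)^k$ is minimized by the uniform law.

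\begin{defi}[Local processes]
A \emph{block factor} assigns spins to $\TT$ by an automorphism-equivariant rule of finite radius, applied to i.i.d.\ vertex labels. Let $\LL$ be the weak closure of the set of laws of block factors. We call its elements \emph{local}.
\end{defi}

The set $\LL$ is compact. Write $\|\nu-\nu'\|_r$ for the total variation distance on $B_r$. Weak convergence is metrized by
\[
\dist(\nu,\nu')=\sum_{r\ge1}2^{-r}|B_r|^{-1}\|\nu-\nu'\|_r\le1 .
\]
For an invariant law $\nu$ with vertex marginal $p$, define the field
\begin{equation}\label{eq:field}
h(\nu)=2d\,(1-p/\pi)\in\mathbb R^q .
\end{equation}

\begin{defi}[Annealing]
Fix $s_1\in(0,1)$ and $T\ge1$, and let $s(t)=s_1t/T$ for $t\in[0,T]$. Start with independent spins of law $\pi$. Each vertex $v$ is updated at rate one. An update at time $t$ resamples $x_v$ with probability proportional to
\begin{equation}\label{eq:update}
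\pi(x_v)\,e^{h(x_v)}\prod_{a\ni v}\psi_s(x_a),
\end{equation}
with $s=s(t)$ and $h=h_t:=h(\nu_t)$. Here $\nu_t$ is the law of this process on $\TT$ at time $t$. On $G_n$ we use the same deterministic schedule $(s(t),h_t)$, and write $\nu^n_t$ for the law at time $t$ given $G_n$.
\end{defi}

Lemma~\ref{lem:dynamics} shows that this is well defined, and that the local statistics on $G_n$ converge to $\nu_t$. If a transitive group of permutations of $[q]$ preserves $P$, then $h_t\equiv0$. The expected number of updates is $Tn$.

\begin{theorem}\label{thm:main}
Let $P$ be non-reconstructible, and let $s_1\in(0,1)$ and $\eps>0$. For every sufficiently large $T$, the following hold.
\begin{enumerate}
\item $\dist(\nu_t,\mu_{s(t)})\le\eps$ for all $t\in[0,T]$.
\item If $P$ is balanced, then $\KL(\nu^n_T\,\|\,\mu_{G_n,s_1})\le\eps n$ with high probability over $G_n$.
\end{enumerate}
In particular, the broadcast process $\mu_1$ is local.
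\end{theorem}

\begin{theorem}\label{thm:color}
Let $q,d\ge3$, and suppose that proper $q$-colorings of the $(d-1)$-ary tree are non-reconstructible. Then a randomized algorithm with running time $O(n)$ finds a proper $q$-coloring of the random $d$-regular graph with high probability.
\end{theorem}

For explicit consequences we use three results on $b$-ary trees.
\begin{itemize}
\item Proper $q$-colorings are non-reconstructible for $b\le q(\ln q+\ln\ln q+1-\ln2-o_q(1))$ \cite{Sly09}.
\item The hard-core model is non-reconstructible at fugacities below $(\ln2-o_b(1))\ln^2b/(2\ln\ln b)$ \cite{BST10}.
\item The symmetric three-state channel with second eigenvalue $\vartheta$ is reconstructible exactly when $b\vartheta^2>1$, for every $b\ge2$ \cite{OAI26}. This is a recent preprint, and only part (3) below depends on it.
\end{itemize}

\begin{cor}\label{cor:explicit}\leavevmode
\begin{enumerate}
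\item Let $\eps>0$, let $q$ be large enough, and let $c\le q(\ln q+\ln\ln q+1-\ln2-\eps)$. Then $G(n,c/n)$, and the random $c$-regular graph for integer $c$, can be properly $q$-colored in time $O(n)$ with high probability.
\item In $d$-regular graphs of sufficiently large girth, a local algorithm finds an independent set of expected density at least $(\ln d+\ln\ln d-\ln\ln\ln d-O(1))/d$, as $d\to\infty$.
\item The symmetric three-state chain on the $d$-regular tree is local if and only if $(d-1)\vartheta^2\le1$. With high probability the random $5$-regular graph is $3$-colorable, and a coloring can be found in time $O(n)$.
\end{enumerate}
\end{cor}

\begin{rem}
If $P$ has full support, one may replace $\mu_{G_n,s_1}$ by $\mu_{G_n,1}$ in Theorem~\ref{thm:main}(2), at a cost of $O((1-s_1)n)$.

We do not prove sampling in total variation, or that $\mu_1$ is itself a factor of i.i.d. We also do not prove the converse prediction that annealing leaves equilibrium beyond the threshold. The time $T$ comes from a compactness argument.
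\end{rem}

\subsection{Proof Overview}
\paragraph{\bf Reduction to an isolation statement.}
Slow annealing produces little entropy per unit time, so its law is usually close to some local Gibbs measure on $\TT$. We show that $\mu_s$ is \emph{isolated} among such measures. Leaving a neighborhood of $\mu_s$ then costs a fixed amount of entropy production. A first moment bound on $G_n$ shows that slow annealing cannot pay this cost.

\medskip
\paragraph{\bf From Gibbs measures to messages.}
Conditioning a Gibbs measure on its tail gives a random fixed point of Belief Propagation. If the measure is close to $\mu_s$, non-reconstruction makes the messages small in mean square. We must show that they vanish. Linearization is not enough, because a sparse set of messages may be of order one. We call these messages \emph{heavy}.

\medskip
\paragraph{\bf The doubling argument.}
Here we use the idea of Huang and Mossel \cite{HM25}. In their setting, at most one child of a vertex carries more than half of the allowed degree of a monomial. So the heavy part follows a single path, along which the Markov chain mixes. The lighter subtrees beside the path are controlled through the Kesten--Stigum condition. To carry information upwards, the degree must therefore double every boundedly many levels.

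We apply this dichotomy with the size of a message in place of the degree. Light messages contract in $L^2$, and a single heavy message decays along its path. Hence almost every heavy message must be fed by heavy messages on two different branches. On a tree, such doubling is merely expensive. For a sparse local process it is impossible, because small subgraphs of $G_n$ are almost forests.

\medskip
\paragraph{\bf Comparison to prior works.}
We use the method of \cite{HM25}, but none of its theorems. The contraction of weak messages is the mechanism behind robust non-reconstruction \cite{JM04}. Lemma~\ref{lem:spectral} is a version of the correlation bounds of \cite{BSV15,BGHV18}. That sparse factors of i.i.d.\ are nearly forests of average degree two appears in \cite{Rah16}. The link between entropy production and the Gibbs property is due to Holley \cite{Hol71}; see \cite{Shr23,LMRRW24} for nonamenable and finite graphs. Tracking relative entropy along a slowly varying family follows Yau \cite{Yau91}. The new step is the isolation statement, Proposition~\ref{prop:isolation}.

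\section{Basic Notation, Properties, and Parameters}\label{sec:basic}

Until Section~\ref{sec:color}, fix a non-reconstructible $P$ and $s_1<1$. Constants $C$ may change from line to line. They depend only on $d,k,P,s_1$ and on their subscripts. For $s\le s_1$, the function $\psi_s$ is bounded above and below by positive constants.

Let $L^2_0(\pi)$ be the space of mean-zero functions on $[q]$, with norm $|\cdot|$. The operator $M_sf(c)=\E_{P_s}[f(x_2)\mid x_1=c]$ is self-adjoint, and $M_s=sM_1$ on $L^2_0(\pi)$. Let $\lambda$ be the norm of $M_1$ on this space.

\begin{lemma}\label{lem:path}
We have $D\lambda^2\le1$. Each $P_s$ is non-reconstructible, and $\dist(\mu_s,\mu_{s'})\le|s-s'|$.
\end{lemma}
\begin{proof}
The first claim is the Kesten--Stigum bound \cite{KS66}. Indeed, suppose that $M_1f=\pm\lambda f$, $|f|=1$ and $D\lambda^2>1$. The sum of $f$ over level $r$ then has covariance $(\pm D\lambda)^r$ with $f(x_o)$, and variance $O((D\lambda)^{2r})$. This contradicts non-reconstruction.

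To sample $\mu_s$, declare each hyperedge active with probability $s$. Use $P$ on active hyperedges and $\pi^{\otimes k}$ on the others. Given the active set, the cluster of $o$ carries the original process and is independent of the other spins. So level $r$ is no more informative than it is for $P$. Coupling the active sets for $s$ and $s'$ gives the last claim.
\end{proof}

Fix $\theta$ with $s_1\lambda<\theta<D^{-1/2}$.

\begin{defi}
A sequence of graphs with $O(n)$ nodes is \emph{thin}, with constant $A\ge2$, if it has two properties.
\begin{itemize}
\item For each fixed $r$, there are $o(n)$ cycles of length at most $r$.
\item For each fixed $\gamma\in(0,1]$ and all large $n$, every set $U$ of at most $A^{-1/\gamma}n$ nodes spans at most $(1+\gamma)|U|$ edges.
\end{itemize}
\end{defi}

For an exchangeable law $Q$ on $[q]^k$ with marginal $p$, put
\[
\Sigma(Q)=\tfrac dkH(Q)-(d-1)H(p),
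\]
where $H$ is Shannon entropy. For a configuration $x$ on $G_n$, let $Q_x$ be the law of $x_a$ for a uniformly random hyperedge $a$, listed in uniformly random order.

\begin{lemma}\label{lem:random}
There are events of probability tending to one such that every sequence $G_n$ chosen from them has thin incidence graphs and satisfies
\begin{equation}\label{eq:count}
\#\{x:Q_x=Q\}\le\exp\big(n\Sigma(Q)+\sqrt n\big)\qquad\text{for all }Q.
\end{equation}
In the same sense, random regular graphs are thin, and $G(n,c/n)$ is thin with $A=2e^3\max(c,1)^2$.
\end{lemma}
\begin{proof}
In each model the expected number of cycles of a given length is bounded. In the configuration model, a given set of $u\le n/C$ nodes spans $m$ or more edges with probability at most $C^u(Cu/n)^m$. There are at most $(Cn/u)^u$ such sets. So the expected number of them that span more than $(1+\gamma)u$ edges is at most $(C'(u/n)^\gamma)^u$. The sum over $1\le u\le(2C')^{-1/\gamma}n$ tends to zero. For $G(n,c/n)$, the corresponding bound is $(en/u)^u(ecu/n)^{(1+\gamma)u}$. A diagonal argument in $r$ and $\gamma$ gives the required events.

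There are at most $e^{nH(p)}$ configurations with spin frequencies $p$. For each of them, the spins in the $dn$ hyperedge slots form a uniformly random arrangement. A given ordered hyperedge type $Q'$ therefore has probability at most $n^C\exp(\frac{dn}kH(Q')-dnH(p))$. Symmetrizing $Q'$ can only increase its entropy, and there are polynomially many types. Markov's inequality gives \eqref{eq:count}.
\end{proof}

From now on, $G_n$ is a deterministic sequence as in Lemma~\ref{lem:random}.

\begin{lemma}\label{lem:dynamics}
The annealing process is well defined, $\nu_t\in\LL$, and $\dist(\nu_t,\nu_{t'})\le|t-t'|$. Fix $t$ and $r$. For all but $o(n)$ vertices of $G_n$, the marginal of $\nu_t^n$ on the ball of radius $r$ is within $o(1)$ of that of $\nu_t$. The empirical distribution of these colored balls converges to the same limit in probability.
\end{lemma}
\begin{proof}
First fix any continuous schedule $h_t$, and realize the updates by independent Poisson clocks and uniform variables. Trace a spin at time $t$ backwards through the updates. The trace reaches distance $j$ with probability at most $(Ct)^j/j!$. So the process is well defined, and block factors approximate it on both $\TT$ and $G_n$. This gives $\nu_t\in\LL$ and, with Chebyshev's inequality, the statements on $G_n$. The Lipschitz bound holds because each vertex is updated at rate one.

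Next, couple the processes for two schedules $h$ and $h'$. The probability $\delta(t)$ of a disagreement at $o$ satisfies $\delta(t)\le C\int_0^t(\delta(u)+|h_u-h'_u|)\,du$. By Gronwall's inequality and Picard iteration, the equation $h_t=h(\nu_t)$ has a unique solution.
\end{proof}

For an invariant law $\nu$, let $K_o$ be the update \eqref{eq:update} at $o$, with parameters $s$ and $h(\nu)$. Define
\[
I(\nu,s)=\sum_{r\ge1}2^{-r}\|\nu-\nu K_o\|_r^2 .
\]
This function is jointly continuous for $s\le s_1$. If it vanishes, then $\nu$ has the single-site conditional laws \eqref{eq:update}. These are strictly positive, so they determine the conditional laws of all finite sets \cite[Chapter~1]{Geo11}. Hence $\nu$ is a Gibbs measure for the weights $\pi e^{h(\nu)}$ and $\psi_s$.

\medskip
\paragraph{\bf Organization of the paper.}
Section~\ref{sec:tools} proves two properties of local processes. {\bf Part I} uses them to show that $\mu_s$ is isolated. {\bf Part II} bounds the entropy production. Section~\ref{sec:main} proves Theorem~\ref{thm:main}, and Section~\ref{sec:color} gives the applications.

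\section{Two constraints on local processes}\label{sec:tools}

An \emph{arc} $e=(v,a)$ is an edge of the incidence graph, directed from its \emph{tail} $v$ to the hyperedge $a$. Its $D$ \emph{predecessors} are the arcs $(w,b)$ with $v\in b$, $b\ne a$ and $w\in b\setminus\{v\}$. We write $e'\to e$ when $e'$ is a predecessor of $e$. Iterating, there are $D^r$ arcs $r$ steps \emph{upstream} of $e$.

A \emph{field over $\nu$} is a bounded, measurable, equivariant family $\xi=(\xi_e)$ of functions of a sample from $\nu$. Its mean and its norms $\|\xi\|_i=(\E|\xi_e|^i)^{1/i}$ do not depend on $e$. Put $(\B\xi)_e=\sum_{e'\to e}\xi_{e'}$.

\begin{lemma}\label{lem:spectral}
For every field $\xi$ over $\nu\in\LL$, with values in $\mathbb R$ or $L_0^2(\pi)$,
\[
\|\B^r\xi\|_2\le C(r+1)D^{r/2}\|\xi\|_2+D^r|\E\xi|.
\]
\end{lemma}
\begin{proof}
We may assume that $\xi$ is real and centered, with variance one. Approximate $\xi_e$ by its conditional expectation given the spins near $e$, and then approximate $\nu$ by block factors. This reduces the claim to the case where $\xi_e$ is an equivariant function of finitely many i.i.d.\ labels.

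Let $\xi_e=\sum_{S\ne\emptyset}\xi_{e,S}$ be the Efron--Stein decomposition, and set
\[
g_e(w)^2=\sum_{S\ni w}|S|^{-1}\,\E\xi_{e,S}^2 .
\]
Then $\sum_wg_e(w)^2=1$, and Cauchy--Schwarz gives $|\E\xi_e\xi_{e'}|\le\sum_wg_e(w)g_{e'}(w)$.

Let $\alpha_j^2$ be the sum of $g_e(w)^2$ over the vertices at distance $j$ from the tail of $e$. Under the stabilizer of $e$, each such vertex has an orbit of size at least $D^{j-1}$. Hence $g_e(w)\le CD^{-j/2}\alpha_j$.

Suppose the tails of $e$ and $e'$ are at distance $m$. Group the vertices $w$ by the nearest of the $2m+1$ nodes on the incidence path between the tails. Within a group, the distances $j,j'$ from $w$ to the two tails have a fixed difference. Each pair $(j,j')$ occurs at most $CD^{(j+j'-m)/2}$ times. Since $\sum_j\alpha_j^2=1$, Cauchy--Schwarz gives
\[
|\E\xi_e\xi_{e'}|\le C(m+1)D^{-m/2}.
\]
Now consider the $D^r$ arcs $r$ steps upstream of a fixed arc. Their tails are at distances $m\le2r$ from each other, and at most $CD^{m/2}$ are at distance $m$ from a given one. Summing the covariances gives $\|\B^r\xi\|_2^2\le C(r+1)^2D^r$.
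\end{proof}

\begin{defi}\label{def:fork}
Let $\HH$ be a set of arcs, and let $R\ge L\ge1$. An arc is \emph{warm} if it lies in $\HH$, or if an arc of $\HH$ lies at most $R$ steps upstream of it. Otherwise it is \emph{cold}. An arc $e\in\HH$ is \emph{forked} if, for some $1\le j\le L$, at least two of the arcs $j$ steps upstream of $e$ are warm.
\end{defi}

The next lemma says that a sparse set cannot sustain itself by doubling. It is important that the loss is only linear in $R$.

\begin{lemma}\label{lem:fork}
For $R\ge L\ge1$ there is $\rho_0>0$ with the following property. Let the indicator of $\HH$ be a field over some $\nu\in\LL$, and suppose that $\rho:=\Pr(e\in\HH)<\rho_0$. Then
\[
\rho\le C_LR\,\Pr(e\in\HH\text{ and $e$ is not forked}).
\]
\end{lemma}
\begin{proof}
Being forked depends on $\HH$ only within a bounded distance. As before, we may therefore assume that $\HH$ is given by a rule of finite radius applied to i.i.d.\ labels. Apply this rule on $G_n$. Let $\HH_0$ consist of the unforked arcs of $\HH$, together with the $o(n)$ arcs of $\HH$ near short cycles. The frequencies of $\HH$ and $\HH_0$ converge in probability to the two probabilities in the statement. So it suffices to prove $|\HH|\le C_LR|\HH_0|+o(n)$.

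\step{Witnesses}
For $e\in\HH\setminus\HH_0$, choose two warm arcs at the same level. Through each, choose a nonbacktracking path that starts with an arc of $\HH$ and ends with $e$, as in Definition~\ref{def:fork}. These two paths form the \emph{witness} of $e$. Each has at most $6R$ nodes. They merge at a node $z(e)$ within distance $2L$ of the tail of $e$. They enter $z(e)$ by different edges and leave it by a third.

\step{Reduction to a forest}
The union of $\HH$ and all witnesses is a subgraph with at most $12R|\HH|$ nodes. Fix $\gamma\in(0,1]$. If $\rho_0$ is small enough, thinness applies to each component $U$ of this subgraph. So $U$ becomes a tree after at most $\gamma|U|+1$ edges are deleted. This is at most $2\gamma|U|$ when $|U|\ge1/\gamma$, and only $o(n)$ smaller components contain a cycle. We thus obtain a forest by deleting at most $24\gamma R|\HH|+o(n)$ edges.

Call $e\in\HH$ a \emph{source} if it lies in $\HH_0$ or its witness has lost an edge. An edge lies in at most $C_R$ witnesses. So the number $N$ of sources satisfies
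\begin{equation}\label{eq:sources}
N\le|\HH_0|+C_R\gamma|\HH|+o(n).
\end{equation}

\step{Counting in the forest}
Let $\mathcal K$ be the union of all paths in the forest between tails of sources. It has at most $N$ leaves, and hence at most $N$ nodes of degree three or more.

Let $e\in\HH$ be an arc that is not a source. Extend each of its two witness paths upstream, by repeatedly following witnesses. The result is a nonbacktracking walk in a finite forest, so it reaches a source. The two extensions join at $z(e)$ to form a path between tails of sources. Therefore $z(e)$ and the initial arcs of both witness paths lie in $\mathcal K$.

If $e$ itself lies in $\mathcal K$, then so does the path from $z(e)$ to $e$, and $z(e)$ has degree at least three in $\mathcal K$. A node equals $z(e)$ for at most $C_L$ arcs $e$. So at most $C_LN$ arcs of $\HH$ lie in $\mathcal K$.

Mark the endpoints of these arcs, and all nodes whose degree in $\mathcal K$ is not two. There are at most $C_LN$ marked nodes, and they cut $\mathcal K$ into at most $C_LN$ paths. For every $e\in\HH$ that is not a source, $z(e)$ lies within distance $6R$ of a marked node in $\mathcal K$. This leaves at most $C_LRN$ possible nodes $z(e)$, and so $|\HH|\le C_LRN$.

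Combine this with \eqref{eq:sources}, and choose $\gamma$ so that $C_LRC_R\gamma\le1/2$.
\end{proof}

\section{\bf Part I: Isolation of the broadcast process}

The goal of this part is the following statement.

\begin{prop}\label{prop:isolation}
There is $\Delta_0>0$ such that the following holds for all $s\le s_1$ and $\nu\in\LL$. If $I(\nu,s)=0$ and $\dist(\nu,\mu_s)\le\Delta_0$, then $\nu=\mu_s$.
\end{prop}

\subsection{Messages from infinity}
Let $\nu\in\LL$ satisfy $I(\nu,s)=0$, and write $h=h(\nu)$. Condition on all spins at distance more than $r$ from a hyperedge $a$. By the Gibbs property, the conditional law of $x_a$ has the form
\begin{equation}\label{eq:belief}
\beta^r_a(x_a)\propto P_s(x_a)\exp\Big(\sum_{v\in a}\eta^r_{(v,a)}(x_v)\Big),\qquad \eta_e^r\in L^2_0(\pi).
\end{equation}
Here $\eta_e^r$ is the Belief Propagation message computed from the spins $r+1$ steps upstream of $e$. The messages are bounded by a constant, because $h$ and $\ln\psi_s$ are bounded. They are also continuous functions of $(\beta_a^r,s)$.

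By reverse martingale convergence, $\beta_a^r$ tends almost surely to a limit $\beta_a$. So $\eta^r$ tends to a field $\eta$ over $\nu$, and \eqref{eq:belief} holds for the limits. Passing to the limit in the recursion for $\eta^r$ gives
\begin{equation}\label{eq:BP}
\eta_{(v,a)}=h+\sum_{b\ni v,\ b\ne a}F\big((\eta_{(w,b)})_{w\in b\setminus\{v\}}\big),
\end{equation}
where $F(f_2,\dots,f_k)$ is the centered version of the function
\[
c\mapsto\ln\E_{P_s}\Big[\exp\sum_{i=2}^kf_i(x_i)\,\Big|\,x_1=c\Big].
\]

Put $y_e=|\eta_e|$ and $\sigma=\|y\|_2$. We need two estimates for \eqref{eq:BP}. The first is Taylor's formula:
\begin{equation}\label{eq:linear}
|\eta_e-h-M_s(\B\eta)_e|\le C\sum_{e'\to e}y_{e'}^2 .
\end{equation}
For the second, let $\osc f=\max f-\min f$, so that $|f|\le\osc f\le C|f|$ on $L^2_0(\pi)$. There is a constant $\kappa<1$ such that, for every predecessor $e'$ of $e$,
\begin{equation}\label{eq:path}
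\osc\eta_e\le\osc h+\kappa\osc\eta_{e'}+\sum_{e''\to e,\ e''\ne e'}\osc\eta_{e''}.
\end{equation}
Indeed, replacing an argument $f_i$ of $F$ by zero changes $F$ by a function of oscillation at most $\osc f_i$. Moreover,
\[
\osc F(f,0,\dots,0)=\osc\ln(M_se^f)\le\kappa\osc f .
\]
This is Birkhoff's theorem \cite{Bir57} that a positive matrix strictly contracts the Hilbert projective metric. The rate is uniform in $s\le s_1$, since the entries of $M_s$ are at least $(1-s_1)\min\pi$.

\begin{lemma}\label{lem:mean}
We have $|\E\eta|+|h|\le C\sigma^2$.
\end{lemma}
\begin{proof}
Let $W=\mathrm{Id}+(k-1)M_s$ on $L^2_0(\pi)$. It is positive semidefinite, since $k\langle f,Wf\rangle$ is the variance of $\sum_if(x_i)$ under $P_s$. Expand a one-vertex marginal of $\beta_a$ to first order and take expectations. This gives $p/\pi-1=W\E\eta+O(\sigma^2)$. By \eqref{eq:field},
\[
h=-2d\,W\E\eta+O(\sigma^2).
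\]
On the other hand, \eqref{eq:linear} gives $h=(\mathrm{Id}-DM_s)\E\eta+O(\sigma^2)$. Since $\mathrm{Id}-DM_s=d\,\mathrm{Id}-(d-1)W$, we obtain
\[
\big(d\,\mathrm{Id}+(d+1)W\big)\E\eta=O(\sigma^2).
\]
The operator on the left is at least $d\,\mathrm{Id}$, and the lemma follows.
\end{proof}

\subsection{Small messages vanish}

\begin{lemma}\label{lem:gap}
There is $\sigma_0>0$, independent of $\nu$ and $s\le s_1$, such that $\sigma\le\sigma_0$ implies $\sigma=0$.
\end{lemma}
\begin{proof}
Otherwise there is a sequence of pairs $(\nu,s)$ along which $0<\sigma\to0$. The notation $o(\cdot)$ refers to this sequence, with all other parameters fixed. Put $\omega_r=C(r+1)(\theta\sqrt D)^r$, with the constant of Lemma~\ref{lem:spectral}. It decays exponentially in $r$.

\step{Heavy arcs account for the mean square}
Iterate \eqref{eq:linear} $r$ times. Bound the term $M_s^r\B^r\eta$ by Lemma~\ref{lem:spectral}, and bound $h$ and $\E\eta$ by Lemma~\ref{lem:mean}. For $i=1,2$ we get
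\[
\|y\|_i\le\omega_r\sigma+C_r\big(\sigma^2+\|y^2\|_i\big).
\]
For $i=1$ we have $\|y^2\|_1=\sigma^2$. Since $r$ is arbitrary,
\begin{equation}\label{eq:L1}
\E y=o(\sigma).
\end{equation}
For $i=2$, fix $r$ with $\omega_r\le1/2$ and use $\sigma^2\le\|y^2\|_2$. This gives $\sigma^2\le C_*\E y^4$ for a constant $C_*$.

Fix $\delta>0$ so small that $C_*\delta^2\le1/2$ and $s_1\lambda+C\delta\le\theta$, with $C$ as in \eqref{eq:linear}. Let $\HH=\{e:y_e>\delta\}$ be the set of \emph{heavy} arcs, and let $\rho$ be its density. Since $y$ is bounded, $\E y^4\le\delta^2\sigma^2+C\rho$. Together with Chebyshev's inequality, this gives
\begin{equation}\label{eq:density}
\sigma^2\le C\rho,\qquad 0<\rho\le\sigma^2/\delta^2\to0 .
\end{equation}
We now use Definition~\ref{def:fork} for this set $\HH$, with $L$ and $R$ to be chosen.

\step{Cold arcs carry little}
If no predecessor of $e$ is heavy, then \eqref{eq:linear} gives $y_e\le|h|+\theta(\B y)_e$. At a cold arc this can be iterated $R$ times:
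\[
y_e\le C_R|h|+\theta^R(\B^Ry)_e .
\]
Apply Lemma~\ref{lem:spectral} to $y$, whose mean is negligible by \eqref{eq:L1}. With Lemma~\ref{lem:mean}, we obtain
\begin{equation}\label{eq:cold}
\|y\,\mathbf 1_{\rm cold}\|_2\le(\omega_R+o(1))\,\sigma .
\end{equation}

\step{A single path cannot feed a heavy arc}
Let $e$ be heavy and not forked. For $0\le j\le L$, at most one arc $j$ steps upstream of $e$ is warm. Let $b_j$ be the oscillation of its message, or zero if there is no such arc. Let $Y_j$ be the sum of $y$ over the cold arcs at that level. By \eqref{eq:path},
\[
b_j\le\kappa b_{j+1}+C(|h|+Y_{j+1})\qquad(0\le j<L).
\]
Since $b_L\le C$,
\[
\delta<b_0\le C\kappa^L+CL|h|+C\sum_{j=1}^LY_j .
\]
Fix $L$ so that the first term is at most $\delta/2$. This choice does not depend on $R$. The second term is eventually at most $\delta/4$, and then $\sum_jY_j\ge\delta/(4C)$. By Chebyshev's inequality, \eqref{eq:cold} and \eqref{eq:density},
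\[
\Pr(e\in\HH\text{ and $e$ is not forked})\le C_{L,\delta}\,(\omega_R^2+o(1))\,\rho .
\]

\step{Conclusion}
For each fixed $R\ge L$, Lemma~\ref{lem:fork} eventually applies, because $\rho\to0$. Dividing by $\rho$ and passing to the limit gives $1\le C_{L,\delta}R\,\omega_R^2$. This is false for large $R$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:isolation}}
\begin{proof}
Suppose the statement fails. Then there are $s^{(j)}\to s$ in $[0,s_1]$ and $\nu^{(j)}\in\LL$ with
\[
I(\nu^{(j)},s^{(j)})=0,\qquad\nu^{(j)}\ne\mu_{s^{(j)}},\qquad\nu^{(j)}\to\mu_s .
\]
In particular $h(\nu^{(j)})\to0$. Since $\beta_a$ is a conditional expectation of $\beta_a^r$, Jensen's inequality gives
\[
\E_{\nu^{(j)}}\|\beta_a-P_s\|_{\rm TV}\le\E_{\nu^{(j)}}\|\beta_a^r-P_s\|_{\rm TV}.
\]
For fixed $r$, the law $\beta_a^r$ depends on finitely many spins and is continuous in the parameters. So the right side tends to $\E_{\mu_s}\|\beta_a^r-P_s\|_{\rm TV}$, computed with zero field.

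Under $\mu_s$, the law proportional to $\pi e^{\eta_e^r}$ is the posterior of the spin at the tail of $e$, given level $r+1$ of its branch. By Lemma~\ref{lem:path}, $\eta_e^r\to0$ in probability, so the last expectation tends to zero as $r\to\infty$. Hence $\beta_a\to P_s$ in probability as $j\to\infty$. The messages are bounded, so $\sigma\to0$.

By Lemma~\ref{lem:gap}, $\eta=0$ for large $j$, and then $h=0$ by Lemma~\ref{lem:mean}. The conditional law of a finite ball given the distant spins is the broadcast law, tilted by the messages that enter the ball. These messages tend to zero. So $\nu^{(j)}=\mu_{s^{(j)}}$, a contradiction.
\end{proof}

\section{\bf Part II: The entropy budget of annealing}

Write $\Delta(t)=\dist(\nu_t,\mu_{s(t)})$ and $I(t)=I(\nu_t,s(t))$. On $G_n$, consider the free energy
\[
\Phi_n(t)=\frac1n\KL(\nu_t^n\,\|\,\pi^{\otimes n})-\frac1n\,\E_{\nu^n_t}\sum_a\ln\psi_{s(t)}(x_a).
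\]
Note that $\Phi_n(0)=0$.

\begin{prop}\label{prop:budget}
There is a constant $C_0$, independent of $T$, such that for all $t\in[0,T]$,
\[
\int_0^tI(u)\,du\le\frac{C_0}T\int_0^t\Delta(u)\,du
\qquad\text{and}\qquad
\limsup_n\Phi_n(t)\le\frac{C_0}T\int_0^t\Delta(u)\,du .
\]
\end{prop}
\begin{proof}
Let $p_t$ and $Q_t$ be the vertex and hyperedge marginals of $\nu_t$. Let $p_t^n$ and $Q^n_t$ be the corresponding marginals of $\nu_t^n$, averaged over $G_n$. Put $\chi_t^2=|p_t/\pi-1|^2$.

\step{Upper bound}
At time $t$, the update kernels $K_v$ are heat-bath updates for the measure
\[
m(x)\propto\mu_{G_n,s(t)}(x)\exp\sum_vh_t(x_v).
\]
For any law $\nu$ of full support, the ratio $\nu K_v/m$ does not depend on $x_v$. Therefore, by Pinsker's inequality,
\[
\sum_x(\nu K_v-\nu)(x)\ln\frac{\nu(x)}{m(x)}
=-\KL(\nu\|\nu K_v)-\KL(\nu K_v\|\nu)\le-\|\nu-\nu K_v\|_{\rm TV}^2 .
\]
Differentiating $\Phi_n$ thus gives
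\[
\Phi_n'(t)\le-\frac1n\sum_v\|\nu_t^n-\nu_t^nK_v\|_{\rm TV}^2
+\sum_ch_t(c)\,\dot p_t^n(c)
-\frac{d s_1}{kT}\,\E_{Q_t^n}\big[\partial_s\ln\psi_s\big]_{s=s(t)} .
\]
We let $n\to\infty$ in the three terms, using Lemma~\ref{lem:dynamics}.
\begin{itemize}
\item Restricting to a ball can only decrease total variation. So the first term has upper limit at most $-I(t)$.
\item The derivative $\dot p^n_t$ is the average expectation of a bounded function of radius one, so it tends to $\dot p_t$. By \eqref{eq:field}, the second term tends to $-d\,(\chi_t^2)'$.
\item We have $\E_{P_s}\partial_s\ln\psi_s=\partial_s\sum_xP_s(x)=0$. So the limit of the third term is at most $CT^{-1}\|Q_t-P_{s(t)}\|_{\rm TV}\le C_0\Delta(t)/T$.
\end{itemize}
All three terms are bounded uniformly in $n$ and $t$. By Fatou's lemma,
\begin{equation}\label{eq:upper}
\limsup_n\Phi_n(t)\le-\int_0^tI(u)\,du-d\chi_t^2+\frac{C_0}T\int_0^t\Delta(u)\,du .
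\end{equation}
This proves the second claim.

\step{Lower bound}
The type $Q_x$ takes polynomially many values, so \eqref{eq:count} gives $H(\nu_t^n)\le n\,\E_{\nu_t^n}\Sigma(Q_x)+o(n)$. By Lemma~\ref{lem:dynamics}, $Q_x\to Q_t$ in probability. Hence
\begin{align*}
\liminf_n\Phi_n(t)&\ge-\Sigma(Q_t)-\E_{p_t}\ln\pi-\tfrac dk\E_{Q_t}\ln\psi_{s(t)}\\
&=\tfrac dk\KL(Q_t\|P_{s(t)})-(d-1)\KL(p_t\|\pi)\ \ge\ -d\chi_t^2 .
\end{align*}
Comparing this with \eqref{eq:upper} proves the first claim.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\begin{proof}
\step{Local statistics}
For $0<\alpha\le\Delta_0$, the set
\[
\{(\nu,s)\in\LL\times[0,s_1]:\ \alpha\le\dist(\nu,\mu_s)\le\Delta_0\}
\]
is compact. By Proposition~\ref{prop:isolation}, the continuous function $I$ has a lower bound $\iota(\alpha)>0$ on it.

We may assume $\eps\le\Delta_0$. The function $\Delta$ is $2$-Lipschitz by Lemmas~\ref{lem:path} and~\ref{lem:dynamics}, and $\Delta(0)=0$. Suppose that it reaches $\eps$, for the first time at $\tau\le T$. It then lies in $[\eps/2,\eps]$ throughout $[\tau-\eps/4,\tau]$. So
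\begin{equation}\label{eq:cost}
\int_0^\tau I(u)\,du\ge\frac\eps4\,\iota(\eps/2).
\end{equation}
Choose $\alpha\in(0,\Delta_0]$ so that $2C_0\alpha$ is less than the right side. On $[0,\tau]$ we have $\Delta\le\alpha+I/\iota(\alpha)$. Proposition~\ref{prop:budget} now gives
\[
\int_0^\tau I(u)\,du\le C_0\alpha+\frac{C_0}{T\iota(\alpha)}\int_0^\tau I(u)\,du .
\]
For $T\ge2C_0/\iota(\alpha)$, the integral is at most $2C_0\alpha$. This contradicts \eqref{eq:cost} and proves (1).

Since $\LL$ is closed, $\mu_{s_1}\in\LL$ for every $s_1<1$. Hence $\mu_1\in\LL$.

\step{Relative entropy}
Let $P$ be balanced. By \eqref{eq:count}, with $p$ denoting the marginal of $Q$,
\[
\frac1n\ln Z_{G_n,s_1}\le\max_Q\Big\{-\KL(p\|\pi)+\frac dk\Big(\E_Q\ln\psi_{s_1}-\KL(Q\|p^{\otimes k})\Big)\Big\}+o(1).
\]
By Jensen's inequality, the inner bracket is at most $\ln\E_{p^{\otimes k}}\psi_{s_1}\le0$. Therefore, by (1) and Proposition~\ref{prop:budget},
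\[
\KL(\nu_T^n\,\|\,\mu_{G_n,s_1})=n\Phi_n(T)+\ln Z_{G_n,s_1}\le(C_0\eps+o(1))\,n .
\]
This holds along every sequence from Lemma~\ref{lem:random}. Replacing $\eps$ by a smaller constant proves (2).
\end{proof}

\section{Proper colorings and explicit bounds}\label{sec:color}

Let $k=2$ and $q,d\ge3$, and let $\mu$ be the broadcast process of proper $q$-colorings. Say that the root of the $D$-ary tree is \emph{frozen at depth $r$} if only one root color is compatible with the colors at depth $r$. Let $f_r$ be the probability of this event under $\mu$.

A color is impossible at the root exactly when some child is frozen to that color. The children are frozen independently, and independently of their colors. Since $q-1\ge2$ colors must be excluded,
\begin{equation}\label{eq:frozen}
f_{r+1}\le D^2f_r^2 .
\end{equation}

\begin{prop}\label{prop:repair}
Suppose that $\mu\in\LL$ and $f_r\to0$, and fix $A\ge2$. There is a randomized algorithm with running time $O(n)$ that has the following property. On any thin sequence of simple graphs with constant $A$, at most $n$ vertices and maximum degree at most $d$, it finds a proper $q$-coloring with high probability.
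\end{prop}
\begin{proof}
By \eqref{eq:frozen}, $f_r$ decays doubly exponentially. So we can choose $r\ge1$ with
\[
2df_r<\alpha:=A^{-(4r+4)}/(4r+3).
\]

\step{An almost proper coloring}
For an edge $uv$, the \emph{branch} at $u$ consists of the vertices within distance $r$ of $u$ after that edge is deleted. Given a coloring, call the branch \emph{free} if the following holds for every color $c$. One can recolor its vertices of depth less than $r$ so that the branch is properly colored and $u$ does not have color $c$. Call $u$ \emph{good} if its ball of radius $r$ is a tree, it lies on no monochromatic edge, and all its branches are free.

Under $\mu$, a vertex is good with probability at least $1-df_r$. Since $\mu\in\LL$, there is a block factor for which this probability exceeds $1-\alpha/2$. Attach trees of large constant depth to the vertices of degree less than $d$, apply the block factor, and discard the added trees. Free branches remain free. There are few short cycles, and goodness depends on labels within a bounded distance. So, with high probability, at most $m=\lfloor\alpha n\rfloor$ vertices are not good. Let $S$ be the set of these vertices.

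\step{Closing the bad set}
We use a standard closure argument, as in \cite{Luc91}. Suppose some connected set of at most $2r+1$ vertices outside $S$ is joined to $S$ by at least two edges. Add it to $S$, and repeat as long as possible.

Each step adds more edges than vertices. After $2m$ steps, $S$ would have at most $(4r+3)m$ vertices and would span at least $|S|+m$ edges. This contradicts thinness with $\gamma=1/(4r+4)$. So the process stops earlier, and thinness applies to every subset of the final set $S$. Every subgraph on $S$ therefore has a vertex of degree at most two. We recolor $S$ properly with three colors, greedily.

\step{Repairing the boundary}
For each edge $uv$ with $v\in S$ and $u\notin S$, consider the branch at $u$. By the stopping rule, these branches avoid $S$ and are pairwise disjoint. They are free, because each such $u$ is good. Recolor each of them so that $u$ avoids the new color of $v$.

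Every edge at a vertex of depth less than $r$ in a branch is either an edge of that branch or its edge $uv$. All untouched edges outside $S$ were already properly colored. So the coloring is now proper.

Every search above takes place in a neighborhood of bounded size, and the closure can be maintained with a queue. The total time is $O(n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:color}]
Non-reconstruction implies $f_r\to0$, and it implies $\mu\in\LL$ by Theorem~\ref{thm:main}. Apply Lemma~\ref{lem:random} and Proposition~\ref{prop:repair}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:explicit}]
(1) Let $c_*$ be the stated upper bound on $c$, and put $d=\lceil c_*+c_*^{2/3}\rceil$. Both $c_*^{2/3}$ and $\ln q$ are $o(q)$. So, for large $q$, proper $(q-3)$-colorings of the $(d-1)$-ary tree are non-reconstructible by \cite{Sly09}. Theorem~\ref{thm:main} and Proposition~\ref{prop:repair} color the subgraph induced by the vertices of degree at most $d$, using $q-3$ colors. This settles the regular case.

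In $G(n,c/n)$, the remaining vertices form a fraction at most $\exp(-\Omega(c_*^{1/3}))$ of the graph, with high probability. For large $q$ this is less than $(2e^3c_*^2)^{-4}$. By thinness with $\gamma=1/4$, they can be colored greedily with the three unused colors.

(2) The hard-core chain with fugacity $w(1+w)^{d-1}$ has density $w/(1+2w)$. Take the fugacity to be $\ln^2d/(4\ln\ln d)$. For large $d$ the chain is non-reconstructible by \cite{BST10}, and so it is local. Taking logarithms gives
\[
dw=\ln d+\ln\ln d-\ln\ln\ln d+O(1).
\]
Apply a sufficiently accurate block factor, and discard both endpoints of every edge with two occupied endpoints.

(3) Suppose that $D\vartheta^2\le1$. The channels with eigenvalue $s\vartheta$, for $s<1$, are non-reconstructible by \cite{OAI26}. Their processes are local by Theorem~\ref{thm:main}, and so is the limit as $s\to1$.

Conversely, let $f$ be a mean-zero unit eigenfunction, and put $\xi_{(v,a)}=f(x_v)$. Then $\|\B^r\xi\|_2\ge|\E\,\xi_e(\B^r\xi)_e|=(D|\vartheta|)^r$. If the process is local, Lemma~\ref{lem:spectral} forces $D\vartheta^2\le1$.

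Proper $3$-colorings have $\vartheta=-1/2$, so they are local for $d=5$. In this case, inclusion--exclusion over the two colors to be excluded gives
\[
f_{r+1}=1-2(1-f_r/2)^4+(1-f_r)^4=f_r\big(1-(1-f_r)^3-f_r^3/8\big).
\]
The last factor is bounded away from one for $f_r\in[0,1]$, so $f_r\to0$. Proposition~\ref{prop:repair} completes the proof.
\end{proof}

\end{document}
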